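\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\dd{\mathrm d}
\def\bp{\mathbf p}
\def\ba{\mathbf a}
\def\fc{\mathfrak c}
\def\sr{\mathsf r}
\def\sR{\mathsf R}
\def\sA{\mathsf A}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Q{\mathbb Q}
\def\M{\mathbb M}

\title{Gluing collars on the Brownian disk:\\ Triangulations of surfaces with simple boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that uniform triangulations of any compact surface, orientable or not, with a fixed number of disjoint simple boundaries have a scaling limit when the boundary sizes are at most of the order of the square root of the volume. In the orientable case, the limit is the Brownian surface of Bettinelli and Miermont. This extends the convergence of Boltzmann triangulations of the annulus obtained by Le Gall and Metz-Donnadieu, and identifies their Brownian annulus with that of Bettinelli and Miermont. We also compute the law of the volume of the free Brownian M\"obius band. The proof reduces every surface to the disk by peeling from a boundary.
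\end{abstract}

\tableofcontents

\section{Introduction}

Large random maps of a given topology are expected to converge, after rescaling, to random metric spaces called Brownian surfaces, which should not depend on the local details of the model. The sphere was treated by Le Gall \cite{LG13} and Miermont \cite{Mie}, and the disk by Bettinelli and Miermont \cite{BM1}. In \cite{BM2}, the latter authors handle all compact orientable surfaces, for bipartite quadrangulations whose boundaries may touch themselves and each other. Subsequential limits were obtained for toroidal triangulations in \cite{BHL} and for non-orientable quadrangulations in \cite{CD}.

We are interested here in triangulations with disjoint simple boundaries, which are the pieces left by the usual explorations of random triangulations. Albenque, Holden and Sun \cite{AHS} proved that Boltzmann triangulations with one boundary converge to the free Brownian disk. Le Gall and Metz-Donnadieu \cite[Theorems 6.1 and 7.1]{LM} proved that planar Boltzmann triangulations with two boundaries of sizes $\lfloor aL\rfloor$ and $\lfloor bL\rfloor$ converge to a space $\mathbb C_{(a,b)}$ obtained by removing a hull from the Brownian disk (see also \cite{ARS}). We extend this result to every topology, to a fixed volume, and to boundaries of negligible size.

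Our main result (Theorem \ref{main}) is as follows. Let $S$ be a compact connected surface, orientable or not, with $k\geq1$ boundary components. Let $T_n$ be uniform among the triangulations of $S$ with $n$ inner vertices and boundary sizes $p_1,\dots,p_k\geq1$, loops and multiple edges being allowed. Suppose that $p_i/\sqrt{3n/4}\to a_i\in[0,\infty)$ for every $i$. Then
\begin{equation}\label{intro}
\Big(T_n,\ (3/n)^{1/4}d_{\rm gr},\ n^{-1}\mu_n,\ \text{boundary curves}\Big)\xrightarrow[n\to\infty]{(d)}\mathbf S_{\ba}
\end{equation}
in the Gromov-Hausdorff-Prokhorov-uniform sense, where $\mu_n$ counts the inner vertices. The law of $\mathbf S_\ba$ depends only on $S$ and $\ba=(a_1,\dots,a_k)$. When $S$ is orientable, $\mathbf S_\ba$ is the Brownian surface of \cite{BM2}. When all the $a_i$ are positive, $\mathbf S_\ba$ is homeomorphic to $S$. Thus the whole range of parameters of \cite{BM2} is covered. We do not treat a growing number of boundaries, nor boundary sizes much larger than $\sqrt n$, for which the limit is not expected to be a surface.

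The only scaling limit used in the proof is that of the disk. We peel by layers from one boundary until the first step that changes the topology. This cuts the triangulation into an annular piece, which we call a collar, and a triangulation of a simpler surface. Two points then have to be settled. The first is the convergence of the collar, which we read off a disk with two marked points. The second is the continuity of the gluing operation. In a disk, a geodesic meets a typical distance level only a bounded number of times, and we transfer this property to other surfaces by local absolute continuity. All arguments apply equally to the quadrangulations of \cite{BM2} and produce the same limit, which is how the limit is identified.

Several ideas come from earlier work. The peeling by layers goes back to Angel \cite{Angel} (see also \cite{CLG}), and its version for general boundaries to Budd \cite{Budd}. The induction on the topology is that of the Tutte equations on surfaces \cite{BC,Gao}. Discrete explorations were used to study pieces of the Brownian disk in \cite{LR,LM}, and part (b) of our Lemma \ref{generic} adapts the monotonicity argument of \cite[Lemma 3.3]{LM}. Controlling a metric gluing through the crossings of the interface is in the spirit of \cite{GM2}, and a related problem of removing a conditioning is solved in \cite{BCFS}.

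As a consequence of \eqref{intro}, the space $\mathbb C_{(a,b)}$ is the annulus of \cite{BM2} with a randomized volume. The Boltzmann measure is also finite on the M\"obius band. The corresponding limit with boundary size $a$ has a volume $V$ satisfying
\[
\E[e^{-s^2V/2}]=\tfrac13\,e^{-as}+\tfrac23\,e^{as/2}\operatorname{erfc}\big(\sqrt{3as/2}\big),\qquad s\geq0 .
\]

Section \ref{sec:prel} introduces the two models and recalls the results on the disk that we use. Section \ref{sec:est} bounds the partition functions, and Section \ref{sec:collar} proves the convergence of collars. The main theorem is proved in Section \ref{sec:main} when all the $a_i$ are positive, and in Section \ref{sec:small} in general. Section \ref{sec:free} deals with the free annulus and the free M\"obius band.

\section{Preliminaries}\label{sec:prel}

\subsection{Triangulations and quadrangulations of a surface}

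A \emph{type} is a compact connected surface $S$ whose $k\geq1$ boundary circles are labelled and oriented. We write $\chi$ for its Euler characteristic. We treat the following two models together, and the word \emph{map} refers to either of them. Maps are considered up to homeomorphisms preserving all decorations.

A \emph{triangulation} is a decomposition of $S$ into triangles, with loops and multiple edges allowed, and with a root vertex on each boundary circle. Its boundaries are thus simple and disjoint, and their lengths are its \emph{perimeters} $\bp=(p_1,\dots,p_k)$. Its \emph{free} vertices are the inner ones. A single edge counts as a triangulation of the disk with perimeter $2$.

A \emph{quadrangulation} is a cellular graph on the closed surface obtained by capping each boundary circle of $S$ with an external face. All other faces have degree $4$, the vertices are properly coloured black and white, and each external face has a white root corner. The perimeters are the half-degrees of the external faces, and all vertices are free. A single vertex counts as a disk with perimeter $0$.

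The \emph{size} $|T|$ of a map is its number of free vertices. We allow a type to carry $m\geq0$ labelled marks, and its maps then have $m$ distinct marked free vertices. With $|\bp|=\sum p_i$, the weight of $T$ is $w(T)=\rho^{|T|}\beta^{|\bp|-\iota\chi}$, where
\[
(\rho,\beta,\iota,\fc)=\Big(\frac1{12\sqrt3},\frac1{12},1,\frac34\Big)\ \text{ for triangulations},\qquad
\Big(\frac1{12},\frac32,-1,2\Big)\ \text{ for quadrangulations}.
\]
The constant $\fc$ will be the mass of a vertex. Let $Z^S_\bp(z)=\sum w(T)z^{|T|}$, the sum being over maps of type $S$ with perimeters $\bp$, and let $Z^S_\bp[n]$ be the coefficient of $z^n$. We write $Z_p$ for the unmarked disk and $Z_p^\bullet$ for the disk with one mark. Normalizing $w$ on these two sets gives the \emph{Boltzmann disk} and the \emph{pointed Boltzmann disk}.

In the two models, the numbers of disks with perimeter $p\geq1$ and size $n$ are respectively (see \cite{Kri,Cur})
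\[
4^{n-1}\frac{(2p+3n-5)!!}{n!\,(2p+n-1)!!}\,p\binom{2p}p,\qquad 3^{f}\,\frac{(2f+p-1)!}{f!\,n!}\,p\binom{2p}p\quad(f=n-p-1).
\]
Stirling's formula and the ratio of consecutive terms in $p$ give
\begin{equation}\label{disk}
Z_p[n]\leq C\sqrt p\,(n+1)^{-5/2}e^{-cp/\sqrt{n+1}},\qquad Z_p[n]\sim C'\sqrt p\,n^{-5/2}e^{-p^2/(2\fc n)},
\end{equation}
the equivalence being valid when $p\to\infty$ and $n\asymp p^2$. Hence $Z_p(1)\sim\kappa p^{-5/2}$ for some $\kappa>0$, and $Z^\bullet_p(1)\asymp p^{-1/2}$. Throughout, $c$ and $C$ are positive constants that may depend on the type and change from line to line.

\subsection{Peeling by layers}\label{sec:peel}

Let $e$ be an edge of the first boundary of $T$, and let $q$ be the perimeter of this boundary. To \emph{peel} $e$ in a triangulation, we remove the incident triangle, splitting its apex if the apex lies on the boundary. In a quadrangulation we erase $e$. Let $U$ be the resulting map, which may be disconnected. Leaving marks aside for the moment, there are four cases.
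\begin{itemize}
\item[(N)] The step reveals a face without reaching the boundary. The type is unchanged and $q$ becomes $q+1$.
\item[(A)] It reaches a boundary $i\neq1$. The two boundaries merge into one of perimeter $q+p_i+\iota$.
\item[(B)] It reaches the first boundary with a twist, and $q$ becomes $q+\iota$.
\item[(C)] It reaches the first boundary without a twist. This boundary splits into two, with perimeters $q'+q''=q+\iota$, and $U$ has one or two components.
\end{itemize}
In the last three cases, the step is specified by the boundary that is reached, a relative orientation, and a \emph{position} on that boundary. For each orientation, the positions are evenly spaced and their number is the perimeter up to an error of at most $1$. (In a quadrangulation, the colours allow exactly one orientation at each edge, and it alternates along the boundary.) Given these data, $T\mapsto U$ is a bijection onto the maps that have the prescribed perimeters and whose type $S'$ belongs to a finite list. This list depends only on $S$, the boundary reached and the orientation, and it is the same in both models. We have $\chi(S')=\chi(S)+1$, $|U|=|T|$ and $w(U)=w(T)$. This is Tutte's decomposition, see \cite{BC,Gao,Cur}.

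A marked vertex can be revealed in case (N) for triangulations, or be left as a component in case (C) for quadrangulations. We then say that the step is of kind (D). It removes one mark and changes $q$ to $q+\iota$.

Suppose that $S$ is not an unmarked disk. A step which is not of kind (D) is called \emph{trivial} if it is of kind (N), or if it cuts off an unmarked disk, which is then added to the explored region. After some trivial steps, the explored region $H$ is a planar map with two distinguished faces. The \emph{bottom} is the original boundary, and the \emph{top} is where the unexplored map is glued. The \emph{height} of a vertex of $H$ is its graph distance in $H$ to the bottom, and $t(H)$ is the least height on the top. We always peel a top edge incident to a top vertex of height $t(H)$, ties being broken by a fixed rule depending on $H$. A region obtained in this way, together with its history, is called a \emph{collar}. We orient its top like its bottom and root it at the next edge to be peeled.

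A path from the bottom to a newly revealed vertex goes through the previous top. It follows by induction that $t(H)$ does not decrease, that all top vertices have height in $[t(H),t(H)+2]$, and that the number of top vertices of height $t(H)$ cannot increase while $t(H)$ is constant. Consequently, however the top is filled, the graph distance from a vertex $x$ of the unexplored map to the bottom is
\begin{equation}\label{height}
t(H)+d_{\rm gr}(x,\text{top})+O(1).
\end{equation}

Trivial steps change the top perimeter by $+1$ with weight $\nu(1)$, equal to $z/\sqrt3$ or $2/3$ according to the model, and by $\iota-j$ with weight $\nu(\iota-j)=2Z_j(z)$. The solution of Tutte's equation for the disk (see \cite{Kri} or \cite[Section 1.1]{Budz} for triangulations, and \cite{Cur} for quadrangulations) can be written
\begin{equation}\label{factor}
1-\sum_s\nu(s)y^{-s}=\sA^{-1}\,(1-\sr/y)\sqrt{1-\sR y}.
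\end{equation}
For triangulations, $(\sA,\sr,\sR)=(\sqrt3f,zf,f^2)$, where the series $f(z)$ solves $3f^2=1+2zf^3$ and $f(0)>0$. For quadrangulations, $\sR=1-\sqrt{1-z}$, $\sr=2/(3-\sR)$ and $\sA=3\sr/2$. In both cases $\sr$, $\sR$ and $\sA/\sA(1)$ are probability generating functions with coefficients equivalent to a multiple of $n^{-3/2}$. In particular $\nu$ is a probability measure when $z=1$. Expanding at $z=1$ gives, in both models,
\begin{equation}\label{expan}
\sR(z)^L\to e^{-s},\qquad\sr(z)^L\to e^{-s/2}\qquad\text{for }z=e^{-\fc s^2/(2L^2)},\ L\to\infty.
\end{equation}

The weight $w(H)$ and the size $|H|$ of a collar are defined so that $w(H)z^{|H|}$ is the product of the contributions of its steps. Let $G_{p,q}(z)$ be the sum of $w(H)z^{|H|}$ over collars with bottom perimeter $p$ and top perimeter $q$. This is the Green function of the walk with steps $\nu$, killed on leaving $\{1,2,\dots\}$.

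\subsection{Convergence of metric spaces and the Brownian disk}

Let $\M_k$ be the space of compact metric spaces equipped with a finite measure, $k$ continuous loops indexed by $\mathbb R/\mathbb Z$, and $k$ nonnegative numbers called perimeters. We use the Gromov-Hausdorff-Prokhorov-uniform metric of \cite{GM1}, extended to several curves, for which $\M_k$ is complete and separable. A convergent sequence can be embedded in one compact space in such a way that sets, measures and loops converge \cite[Proposition 1.5]{GM1}.

From now on $L\geq1$ is a scale parameter tending to infinity. We view a map as an element of $\M_k$ by giving length $c_L=\sqrt{3/2}\,L^{-1/2}$ to each edge and mass $\fc L^{-2}$ to each free vertex. The loops run along the boundaries at constant speed, and the perimeters are divided by $L$. A collar, with its own graph metric and the $|H|$ free vertices that it contains, is likewise an element of $\M_2$. Distances are rescaled unless we speak of graph distances, and $V(\cdot)$ denotes the total mass.

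We use the following results. If $p/L\to a>0$, the Boltzmann disk converges in both models to the free Brownian disk with perimeter $a$. For triangulations this is \cite[Theorem 1.1]{AHS}. For quadrangulations it follows from \eqref{disk} and \cite[Theorem 4.1]{GM1}, which states that uniform quadrangulations of the disk with $\fc n/L^2\to v>0$ converge to the Brownian disk with perimeter $a$ and volume $v$. (Vertices are weighted by their degrees in \cite{GM1}. This makes no difference, since Schaeffer's bijection matches the inner faces with distinct incident vertices and misses only $p+1$ vertices.)

The free Brownian disk $D$, with measure $\mu$, is almost surely \emph{regular} in the following sense.
\begin{itemize}
\item[(R1)] It is a geodesic space homeomorphic to the closed disk, and its loop is a homeomorphism onto $\partial D$ \cite{Bet,BM1,GM1}.
\item[(R2)] For all small $\ve$, every ball of radius $\ve$ has volume between $\ve^{4+1/5}$ and $\ve^{4-1/5}$ \cite[Section 3.2]{GM2}.
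\item[(R3)] The measures $\ve^{-2}\mu(\cdot\cap\{d(\cdot,\partial D)\leq\ve\})$ converge weakly, as $\ve\to0$, to the perimeter times the image of Lebesgue measure under the loop \cite[Theorem 9]{LG22}.
\end{itemize}

For sequences of finite measures, we write $P_L\lhd Q_L$ if, for every $\alpha>0$, there is $C$ such that for large $L$ we have $P_L\leq CQ_L$ outside a set of $P_L$-measure at most $\alpha$. By \eqref{disk}, the Boltzmann disk and the pointed Boltzmann disk (with its mark forgotten) are related in this way in both directions. A statement involving auxiliary constants holds \emph{with high probability} if these constants can be chosen so that it fails, for all large $L$, on a set of arbitrarily small measure.

\section{Estimates for the partition functions}\label{sec:est}

We need bounds that hold both for the sum over all sizes and for each individual size. Let $z_L=e^{-\fc/L^2}$ and, for a series $f=\sum f_nz^n$ with nonnegative coefficients, set
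\[
\|f\|=f(z_L)+\|f\|_*,\qquad\|f\|_*=\sup_n\,nf_nz_L^n.
\]
Since $\|fg\|_*\leq\|f\|_*\,g(z_L)+f(z_L)\,\|g\|_*$, we have $\|fg\|\leq\|f\|\,\|g\|$.

\begin{lemma}\label{green}
For all $p,q\geq1$,
\begin{equation}\label{G}
G_{p,q}=\sA\sum_{i=1}^{p\wedge q}\binom{2(p-i)}{p-i}\Big(\frac{\sR}4\Big)^{p-i}\sr^{\,q-i},\qquad\|G_{p,q}\|\leq C\,\frac{q\sqrt p}{p+q}\,e^{-c|p-q|/L}.
\end{equation}
\end{lemma}

\begin{proof}
Cut a path from $p$ to $q$ at its last visit to its minimum $i$. The first part is counted by the renewal sequence $(u_j)$ of the weak descending ladder heights. By time reversal, the second part is counted by the $(q-i)$-th power of the generating function of the first passage at $+1$. Formula \eqref{factor} is the Wiener-Hopf factorization of $\nu$, so this generating function is $\sr$ and $\sum u_jy^j=\sA(1-\sR y)^{-1/2}$. The identity follows.

Let $\Sigma_j$ be a sum of $j$ independent variables with generating function $\sR$. Gnedenko's local limit theorem gives $\P(\Sigma_j=n)\leq Cj^{-2}$, so that
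\[
n\P(\Sigma_j=n)=j\sum_ll\,\P(\Sigma_1=l)\,\P(\Sigma_{j-1}=n-l)\leq Cj\Big(j^{-2}\sum_{1\leq l\leq j^2}l^{-1/2}+j^{-1}\Big)\leq C.
\]
Also $\sR(z_L)\leq e^{-c/L}$. Writing $\sR^j$ as a product of two nearly equal powers, we get $\|\sR^j\|\leq Ce^{-cj/L}$. The same holds for $\sr$, and $\|\sA\|\leq C$. It remains to note that $\sum_{i\leq p\wedge q}(p-i+1)^{-1/2}\leq Cq\sqrt p/(p+q)$.
\end{proof}

Set $e(S)=m-\chi$. This is $-1$ for the unmarked disk, and $0$ for the pointed disk, the annulus and the M\"obius band. The other types have $e(S)\geq1$ and are called \emph{stable}. Stopping the peeling at its first nontrivial step, we obtain
\begin{equation}\label{rec}
Z^S_\bp=\sum_{q\geq1}G_{p_1,q}\,F_q,
\end{equation}
where $F_q$ is the sum, over nontrivial steps and types $S'$, of the partition function of the remaining map (times $Cz$ for a step of kind (D)). Each component of $S'$ has a smaller value of $e$ than $S$. If $S$ is stable, no component is an unmarked disk.

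We say that this decomposition of a map is \emph{$\ve$-good} if the step is not of kind (D), if $\ve\leq q/L\leq1/\ve$, and if, in cases (B) and (C), the position is at least $\ve L$ away from the peeled edge along the top.

\begin{lemma}\label{bounds}
Write $\ba=\bp/L$, $\bar Z^S_\bp=L^{5\chi/2-2m}\|Z^S_\bp\|$ and $\Pi(\ba)=e^{-c|\ba|}\prod_i\sqrt{a_i}$. Uniformly in $L\geq1$ and in positive $\bp$,
\[
\bar Z^S_\bp\leq C\,\Pi(\ba)/|\ba|\quad\text{if }e(S)=0,\qquad\bar Z^S_\bp\leq C\,\Pi(\ba)\quad\text{if $S$ is stable}.
\]
If $S$ is stable, the terms $q\leq\ve L$ of \eqref{rec} contribute at most $C\ve\,\Pi(\ba)$. If $S$ is not a disk with at most one mark, and $\ba$ stays in a compact subset of $(0,\infty)^k$, the contribution of the decompositions that are not $\ve$-good tends to $0$ as $L\to\infty$ and then $\ve\to0$.
\end{lemma}

\begin{proof}
By \eqref{disk}, $\bar Z\leq Ca^{-5/2}e^{-ca}$ for the disk and $\bar Z\leq Ca^{-1/2}e^{-ca}$ for the pointed disk. Put $b=q/L$ and $\bar F(b)=L^{3/2+5\chi/2-2m}\|F_q\|$. By Lemma \ref{green},
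\begin{equation}\label{recbar}
\bar Z^S_\bp\leq\frac CL\sum_{q\geq1}\frac{b\sqrt{a_1}}{a_1+b}\,e^{-c|a_1-b|}\,\bar F(b).
\end{equation}
Moreover, $\bar F$ is at most $L^{-1}\sum\bar Z^{S'}$, summed over positions and types, plus $CL^{-1/2}\bar Z^{S'}$ for kind (D). If $S'$ has two components, $\bar Z^{S'}$ stands for a product.

For the annulus only (A) occurs, and $\bar F\leq Ca_2(b+a_2)^{-5/2}e^{-c(b+a_2)}$. Bounding $b/(a_1+b)$ either by $1$ or by $b/a_1$ gives $\bar Z\leq C\min(\sqrt{a_1/a_2},\sqrt{a_2/a_1})\,e^{-c|\ba|}$, as required. For the M\"obius band only (B) occurs, $\bar F\leq Cb^{-3/2}e^{-cb}$, and $\bar Z\leq Ce^{-ca_1}$, which is also sufficient.

For stable $S$ we argue by induction on $e(S)$. After decreasing $c$, every component of $S'$ satisfies the bound $C\Pi/|\ba|$. Let $\Pi'=e^{-c(b+a_2+\dots+a_k)}\prod_{i\geq2}\sqrt{a_i}$. The contributions to $\bar F/\Pi'$ are then bounded, up to constants, by
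\[
\frac{\sqrt{a_i}}{\sqrt{b+a_i}}\ \text{ for (A)},\qquad\sqrt b\ \text{ for (B)},\qquad b+\int_0^b\frac{\dd u}{\sqrt{u(b-u)}}\ \text{ for (C)},\qquad\frac1{\sqrt{Lb}}\ \text{ for (D)}.
\]
The two terms for (C) correspond to one and to two components. The single term where nothing but marked vertices remains is also bounded. Thus $\bar F\leq C\Pi'$ with a smaller $c$, and \eqref{recbar} gives both claims about stable types. The last assertion follows because all the above bounds are integrable in $b$ and $u$, and the term (D) contributes $O(L^{-1/2})$.
\end{proof}

Adding marks only multiplies $Z^S_\bp[n]$ by a falling factorial of $n$. Applying the lemma with additional marks and $L=\sqrt n$ (or directly with $L=1$ for bounded $n$), we get for every type
\begin{equation}\label{point}
Z^S_\bp[n]\leq C(n+1)^\gamma\,e^{-c|\bp|/\sqrt{n+1}}\prod_i\sqrt{p_i},\qquad\gamma=m-1-\tfrac54\chi-\tfrac k4 .
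\end{equation}

We now introduce finite measures on maps and on collars with bottom perimeter $p$:
\begin{gather*}
W^S_\bp(T)=(\kappa L^{-5/2})^{-\chi}(\fc L^{-2})^m\,w(T)z_L^{|T|},\qquad W^S_{\bp,n}=\fc^{-1}L^2\,W^S_\bp(\,\cdot\,;|T|=n),\\
\Gamma_p(H)=\kappa L^{-3/2}w(H)z_L^{|H|}.
\end{gather*}
We use the same formulas when the type has two components. Apart from steps of kind (D), the decomposition reads
\begin{equation}\label{decomp}
W^S_{\bp,n}(\dd T)=\Gamma_{p_1}(\dd H)\,\frac1L\sum_{\text{positions},\,S'}W^{S'}_{\bp',\,n-|H|}(\dd U),
\end{equation}
and similarly without the constraint on the size. Let us record some consequences of the preceding bounds, when $\bp/L$ stays in a compact subset of $(0,\infty)^k$.

First, by \eqref{G}, $\Gamma_p$ has bounded mass, and under $\Gamma_p$ the variable $b=q/L$ is tight and has a bounded discrete density. Second, by \eqref{point}, the mass of $W^S_{\bp,n}$ is bounded uniformly in $n$, and it is small when $n/L^2$ is small. Third, let $S$ be as in the last assertion of Lemma \ref{bounds}. Under $W^S_\bp$, and also under $W^S_{\bp,n}$ when $n\asymp L^2$, the decomposition is $\ve$-good with high probability. Together with \eqref{decomp}, this shows that under either measure
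\begin{equation}\label{contig}
\text{the law of the collar }H\ \lhd\ \Gamma_{p_1}.
\end{equation}

\section{Convergence of collars}\label{sec:collar}

In this section $p/L\to a>0$. We prove that $\Gamma_p$ has a limit by looking at collars inside a disk.

\subsection{A deterministic lemma}

Let $X_L$ be a map of the disk built from a collar $H_L$ in one of two ways. Either $j=1$ and the top is filled with a disk $U^1_L$, or $j=2$ and we make a step of kind (C) and fill the two holes with disks $U^1_L,U^2_L$.

\begin{lemma}\label{det}
Assume that $X_L$ and $U^i_L$ converge in $\M_1$ to regular disks $X$ and $D^i$. If $j=1$, assume that the perimeters of $X$ and $D^1$ differ. Then $(H_L)$ is relatively compact in $\M_2$. Along a subsequence of any subsequence, $H_L\to H$, $c_Lt(H_L)\to t>0$, and the natural maps converge to $1$-Lipschitz maps $\phi_i:D^i\to X$ and $\psi:H\to X$. With $h=d(\cdot,\partial X)$, they have the following properties.
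\begin{itemize}
\item[\rm(i)] The map $\phi_i$ is injective and sends the interior of $D^i$ onto a component $O_i$ of $\{h>t\}$. It sends the loop of $D^i$ to a parametrization of $\partial O_i$ that is oriented like $\partial X$ and has constant speed for the measure $\lim\ve^{-2}\mu_X(\cdot\cap O_i\cap\{h\leq t+\ve\})$. The mass of this measure is the perimeter of $D^i$. If $j=2$, then $\bar O_1\cap\bar O_2$ is a single point, at which both loops start.
\item[\rm(ii)] The complement $H^\circ$ of the top is dense in $H$, and $\psi$ is a locally isometric homeomorphism from $H^\circ$ onto $X\setminus\bigcup\bar O_i$. It sends $\mu_H$ to the restriction of $\mu_X$ to $X\setminus\bigcup O_i$, the bottom loop to the loop of $X$, and the top loop to the concatenation of the loops in {\rm(i)}.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $c_Lt(H_L)\to t$ and, by the Arzel\`a-Ascoli theorem, that the maps $U^i_L\to X_L$ converge to maps $\phi_i$. By \eqref{height}, $h\circ\phi_i=t+d(\cdot,\partial D^i)$. A path of $X_L$ cannot leave $U^i_L$ before reaching its boundary. Hence $\phi_i$ is injective, open, locally isometric and measure preserving on the interior of $D^i$. The image $O_i$ of this interior is connected, open, and closed in $\{h>t\}$, so it is a component of $\{h>t\}$. For the same reason $O_1\neq O_2$ if $j=2$. Suppose that $t=0$. As the interior of $X$ is connected, we must have $j=1$ and $O_1=X\setminus\partial X$. Then (R3) shows that $X$ and $D^1$ have the same perimeter. Therefore $t>0$.

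Suppose that two points of $\partial D^i$ have the same image $y$. A crosscut of $D^i$ joining them is sent to a Jordan curve $J$, on which $h>t$ except at $y$. Let $I$ be the inner domain of $J$. A geodesic from a point of $I$ to $\partial X$ crosses $J$, so $h>t$ on $I$, and thus $I\subset O_i$. Then $\phi_i^{-1}(I)$ contains one side of the crosscut, and a whole arc of $\partial D^i$ is sent to $\bar I\cap\{h=t\}=\{y\}$. By (R3), the ball of radius $\ve$ around $y$ has volume at least $c\ve^2$, which contradicts (R2). So $\phi_i$ is injective.

If $j=2$, the two loops start at the same point. If $\bar O_1$ and $\bar O_2$ had a second common point, two crosscuts would form a Jordan curve. Its inner domain would lie in $\{h>t\}$ and would connect $O_1$ to $O_2$, which is impossible.

The statement about the speed follows from (R3). For the orientation, take three disjoint arcs crossing the annulus between $\partial X$ and $\partial O_i$. Approximate them by paths of $X_L$ that start from the boundary and are stopped on reaching $U^i_L$. These paths are disjoint for large $L$, so by planarity their endpoints are in the same cyclic order on the two boundaries. Both limiting loops are injective, so the parameters of the endpoints converge, and the same holds for the three arcs. This proves (i).

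We turn to $H_L$. If $x\in H_L$ is at distance $s$ from the top, then
\begin{equation}\label{loc}
d_{X_L}(x,x')\geq\min\big(s,d_{H_L}(x,x')\big)\qquad\text{for all }x'\in H_L.
\end{equation}
Let $\eta<t$. Starting from a top vertex and following a geodesic towards the bottom for a length $\eta$, we reach a point at distance $\eta-o(1)$ from the top. Thus every point of $H_L$ is within distance $2\eta$ of a point at distance at least $\eta-o(1)$ from the top. By \eqref{loc}, the spaces $H_L$ are uniformly totally bounded, and their bottom loops are equicontinuous.

Consider next an arc of the top with diameter at most $\eta$ in $X_L$ and diameter $\Delta$ in $H_L$. It contains $\lfloor\Delta/5\eta\rfloor$ points at mutual distances at least $4\eta$ in $H_L$. Move each of them down by $\eta$. By \eqref{loc}, we obtain points of a ball of radius $2\eta$ in $X_L$ at mutual distances at least $\eta-o(1)$. By (R2), for small $\eta$ and large $L$ there are at most $\eta^{-1/2}$ such points. Hence $\Delta\leq10\sqrt\eta$. Short arcs of the top have small diameter in $X_L$, since the loops of $U^i_L$ are equicontinuous. So the top loops are equicontinuous in $H_L$, and $(H_L)$ is relatively compact.

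Finally, (ii) follows by passing to the limit in \eqref{loc} and in the decomposition of $X_L$, of its measure and of the top loop.
\end{proof}

We apply the lemma to random sequences through the Skorokhod representation theorem. Almost sure relative compactness of $(H_L)$ then implies tightness, by Egorov's theorem applied to covering numbers and moduli of continuity.

Let $W^\bullet_p$ and $W_p^{\bullet\bullet}$ be the measures for the disk with one and two marks. They converge to $a^{-5/2}e^{-V}$ times the law of the free Brownian disk, the marks being distributed according to its volume measure. Let $\zeta(a)>0$ be the limiting mass of $W^\bullet_p$. Under $W_p^{\bullet\bullet}$, outside a set whose measure tends to $0$, the first nontrivial step separates the two marks. The collar and the two disks then have law
\begin{equation}\label{two}
\Gamma_p(\dd H)\,\frac1L\sum_{q'+q''=q+\iota}W^\bullet_{q'}(\dd U^1)\,W^\bullet_{q''}(\dd U^2),
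\end{equation}
for each of the two ways of assigning the marks. In particular $\Gamma_p\lhd$ the law of the collar under $W_p^{\bullet\bullet}$. By Lemma \ref{det} with $j=2$, the measures $\Gamma_p$ are tight on $\M_2$, and under them $c_Lt(H)$ is tight in $(0,\infty)$.

\subsection{The height of a collar is generic}

Let $\Q_L$ be the measure under which $H$ has law $\Gamma_p$ and, given $H$, $(U,x)$ is a pointed Boltzmann disk filling its top. Let $X$ be the resulting disk. Let $\Q'_L$ be the law of a triple $(X,x,r)$, where $(X,x)$ is a pointed Boltzmann disk of perimeter $p$ and $r=\lfloor\mathbf e/c_L\rfloor$, with $\mathbf e$ an independent standard exponential variable.

\begin{lemma}\label{level}
The law of $(X,x,t(H))$ under $\Q_L$ is $\lhd\ \Q'_L$.
\end{lemma}

\begin{proof}
Continue to peel $X$, and let $\tau$ be the number of further steps until $t(H)$ increases or $x$ is revealed. Suppose that the current perimeter is $q\geq2$. With probability $\frac12\nu(-1)Z^\bullet_{q-1}(1)/Z^\bullet_q(1)\geq c$, the next step removes from the top a vertex of least height incident to the peeled edge. If $q=1$, it reveals $x$ with probability at least $c$. The number of top vertices of least height cannot increase before time $\tau$, so $\E[\tau\mid H]\leq Cq$.

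Hence, with high probability, $q\leq AL$, $\tau\leq AL$ and $c_Lt(H)\leq A$ for some constant $A$. For a given $(X,x,r)$, at most $AL+1$ collars of $X$ have $t(H)=r$ and $\tau\leq AL$. If $q\leq AL$, each of them has mass at most $\kappa L^{-3/2}w(X)/Z^\bullet_q(1)\leq C_AL^{-3/2}w(X)/Z_p^\bullet(1)$. The total is at most $C'_A\,\Q'_L(X,x,r)$.
\end{proof}

In particular, Lemma \ref{det} with $j=1$ applies under $\Q_L$. Its condition on the perimeters holds because the limiting law of $b$ has a density.

Whenever a space is glued from two pieces $H$ and $U$, we call \emph{chain} a finite sequence of paths, each lying in one piece, such that the end of each path is glued to the start of the next. Its length is the sum of the lengths of the paths. For $y,y'\in H\sqcup U$, let $d^{(K)}(y,y')$ be the least length of a chain from $y$ to $y'$ with at most $K$ jumps between paths. The glued metric is $\inf_Kd^{(K)}$. We call the glued set the \emph{interface}.

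\begin{lemma}\label{generic}
{\rm(a)} For every $\eta>0$, under $\Q_L$, we have $d^{(K)}\leq d_X+\eta$ on $H\sqcup U$ with high probability, for a suitable constant $K$.

{\rm(b)} Under any subsequential limit of $\Gamma_p$, the distance between two points of $H^\circ$ is almost everywhere the infimum of the lengths of paths joining them in $H^\circ$.
\end{lemma}

\begin{proof}
By Lemma \ref{det}, there is $\sigma\in(0,\eta)$ such that, with high probability, every point of $H$ or $U$ is within distance $\eta$, in its own piece, of a point at distance more than $3\sigma$ from the interface. Choose, as a function of $X$, a $\sigma$-net of vertices of minimal cardinality $N$. This variable is tight. Every point of $H$ or $U$ is then within distance $2\eta$, in its own piece, of a net point outside the interface. So it suffices to consider pairs of such net points.

(a) Choose, as a function of $X$, a geodesic between any two net points. Call an integer $r$ bad if these geodesics make more than $K$ visits to vertices whose graph distance to $\partial X$ is in $[r,r+2]$. There are at most $3N^2(c_L^{-1}\operatorname{diam}X+1)/K$ bad integers. For large $K$, the integer $r$ is therefore not bad with high probability under $\Q'_L$. By Lemma \ref{level}, the same holds for $t(H)$ under $\Q_L$. Each geodesic then visits the interface at most $K$ times, and is a chain with at most $2K$ jumps.

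(b) Let $V_r$ be the set of vertices of $X$ that cannot be joined to $x$ by a path staying at graph distance more than $r$ from $\partial X$. For two net points, let $f(r)$ be the minimum of a constant $A$ and of their rescaled distance in the subgraph induced by $V_r$, with $f(r)=A$ if this distance is not defined. The function $f$ is nonincreasing. With $s=\lfloor\delta/c_L\rfloor$, at most $N^2A(s+2)/\eta$ integers $r$ satisfy $f(r-s)>f(r+2)+\eta$ for some pair. By Lemma \ref{level}, for small $\delta$, $t=t(H)$ is with high probability not one of them.

Now the image of $H$ in $X$ has its vertices in $V_{t+2}$, and $V_{t-s}$ is at graph distance at least $s$ from $U$. Take $A$ larger than $\operatorname{diam}H+\eta$, which is possible by tightness. Then any two net points of $H$ outside the interface are joined by a path that stays at distance $\delta-o(1)$ from the top and whose length exceeds their distance in $H$ by at most $\eta$. We conclude by letting $L\to\infty$ and then $\eta\to0$.
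\end{proof}

\subsection{Identification of the limit}

\begin{proposition}\label{collar}
If $p/L\to a>0$, then $\Gamma_p$ converges weakly to a measure $\Gamma^\infty_a$, which is the same in both models. Almost every $H$ under $\Gamma_a^\infty$ is homeomorphic to an annulus, and its two loops are parallel parametrizations of the boundary circles. Moreover $\Gamma^\infty_a(V<v)>0$ for every $v>0$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be a subsequential limit, in either model. Under $W_p^{\bullet\bullet}$, let $x,y$ be the marks, let $u=q'/L$, and let $i$ be the index of the disk containing $x$. Take a joint subsequential limit of $(X,x,y,H,u,i)$. The law of $(X,x,y)$ does not depend on the subsequence or on the model. By \eqref{two}, for each $i$, the law of $(H,u)$ is $\Gamma(\dd H)\,\mathbf 1_{\{0<u<b\}}\zeta(u)\zeta(b-u)\,\dd u$, where $b$ is the top perimeter of $H$.

Let $\theta_uH$ be $H$ with the origin of its top loop moved forward by a length $u$. Set $(H',u')=(H,u)$ if $i=1$, and $(H',u')=(\theta_uH,b-u)$ if $i=2$. We claim that $(X,x,y)$ determines $(H',u')$. By Lemma \ref{det}, $t$ is the supremum of the levels $s$ such that $x$ and $y$ are in the same component of $\{h>s\}$. This determines the components $O_x$ and $O_y$ of $\{h>t\}$ containing $x$ and $y$. Part (i) of the lemma then determines their parametrized boundaries and their perimeters $u'$ and $b-u'$. By part (ii) and Lemma \ref{generic}(b), $H'$ is the completion of $X\setminus(\bar O_x\cup\bar O_y)$ for the intrinsic metric, and $\psi$ is the continuous extension of the identity. The map $\psi$ is injective except above the common point of $\bar O_x$ and $\bar O_y$, which has zero mass. So the measure and the loops of $H'$ are determined as well, the top loop running first around $O_x$. This proves the claim.

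Coupling two subsequential limits so that they share $(X,x,y)$, we see that the law of $(H',u')$ is always the same. Let $F$ be bounded and measurable, and set $\bar F(H)=b^{-1}\int_0^bF(\theta_uH)\,\dd u$. Integrating $F(H')/(b\,\zeta(u')\zeta(b-u'))$ shows that $\Gamma(F)+\Gamma(\bar F)$ is the same for all limits. Applying this to $\bar F$ in place of $F$ determines $\Gamma(\bar F)$, and hence $\Gamma(F)$.

The topological statement follows from Lemma \ref{det} with $j=1$, in which case $\psi$ is a homeomorphism onto $X\setminus O_1$. For the last statement, keep in \eqref{G} only the terms with $p-i\leq\sigma L$ and $q-i\leq\sigma L$. At $z=1$ their total weight is of order $(\sigma L)^{3/2}$. In each of them the size is a sum of at most $2\sigma L+1$ independent variables with tails of order $n^{-1/2}$. For small $\sigma$, the volume is thus less than $v/2$ with probability at least $1/2$.
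\end{proof}

\section{Convergence to Brownian surfaces}\label{sec:main}

\subsection{Statement of the result}

\begin{theorem}\label{main}
Let $S$ be an unmarked type with $k\geq1$ boundaries, and let $\ba\in[0,\infty)^k$. There is a random element $\mathbf S_\ba$ of $\M_k$ with the following property. In either model, let $T_n$ be uniform among the maps of type $S$ with size $n$ and positive perimeters $\bp=\bp(n)$, and let $L=\sqrt{\fc n}$. If $\bp/L\to\ba$, then $T_n$ converges in distribution to $\mathbf S_\ba$ in $\M_k$.

If $S$ is orientable of genus $g$, then $\mathbf S_\ba$ is the Brownian surface of \cite{BM2} with genus $g$, perimeters $\ba$ and unit volume. If all the $a_i$ are positive, $\mathbf S_\ba$ is almost surely homeomorphic to $S$.
\end{theorem}

For triangulations $c_L=(3/n)^{1/4}$, and we obtain \eqref{intro}. For quadrangulations $c_L=(9/8n)^{1/4}$, and the number of inner faces is $n-|\bp|-\chi\sim n$. When $S$ is orientable, our uniform quadrangulation has the law of that of \cite{BM2} once roots and colours are forgotten. The identification of $\mathbf S_\ba$ is therefore a consequence of the convergence and of \cite[Theorem 1.1]{BM2}, each loop being replaced by its range and its length measure.

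In this section we prove the following statement, which gives the theorem when all the $a_i$ are positive.

\begin{proposition}\label{prop}
Let $S$ be an unmarked type, $\ba\in(0,\infty)^k$ and $v>0$. There is a nonzero finite measure $\mathcal W^S_{\ba,v}$ such that, in both models, $W^S_{\bp,n}\to\mathcal W^S_{\ba,v}$ weakly whenever $\bp/L\to\ba$ and $\fc n/L^2\to v$. It is carried by spaces homeomorphic to $S$ whose loops parametrize the oriented boundary circles.
\end{proposition}

The proof is by induction on $-\chi$. Since the convergence is stated along all sequences, it is uniform on compact sets of parameters.

\subsection{The disk with a fixed volume}

For quadrangulations of the disk, the proposition was recalled in Section \ref{sec:prel}. To obtain it for triangulations, let $F$ be a bounded Lipschitz function on $\M_1$ and set $g_L(n)=W^{\bullet\bullet}_{p,n}(F)$. We view $g_L$ as a function of $v=\fc n/L^2$. These functions are bounded, and the measures $g_L\,\dd v$ have the same weak limit in both models. It is enough to show that they are asymptotically equicontinuous on compact subsets of $(0,\infty)$. They then converge pointwise to the same limit in both models, and we divide by the value for $F=1$.

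Let $D$ be the first disk of perimeter at least $\delta L$ cut off by a trivial step, if there is one. Let $l$ be its perimeter. Under $\nu$ at $z=1$, such a step has probability of order $(\delta L)^{-3/2}$. So the $\Gamma_p$-measure of collars without such a disk is at most $C\delta^{3/2}$. By \eqref{factor}, the total weight at $z_L$ of all sequences of steps is $O(L^{3/2})$. Cutting the collar at the step that produces $D$, we see that the law of $D$ under $\Gamma_p$ is at most $C$ times that of a Boltzmann disk whose perimeter has law proportional to $Z_l(1)\mathbf 1_{\{l\geq\delta L\}}$.

By \eqref{contig}, the following therefore holds with high probability under $W^{\bullet\bullet}_{p,n}$, for small $\delta$ and uniformly for $v$ in a compact set: $D$ exists, $l\leq\sqrt\delta L$, and the diameter and volume of $D$ are as small as we wish.

Under $W^{\bullet\bullet}_p$, given the steps before $D$, its perimeter and the map left unexplored after it, the law of $D$ is proportional to $W_l$, the measure for the unmarked disk. Let $\tilde F$ be the corresponding conditional expectation of $F$. Replacing $D$ by another disk moves the map in $\M_1$ by at most a constant times the sum of their diameters and volumes. Thus $g_L(n)$ is, up to an error that vanishes with $\delta$,
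\[
W^{\bullet\bullet}_{p,n}\big(\tilde F\,;\,l\leq L\big)=W^{\bullet\bullet}_p\Big(\tilde F\cdot\fc^{-1}L^2\,\pi_l\big(n-|X|+|D|\big)\,;\,l\leq L\Big),
\]
where $X$ is the whole map and $\pi_l$ is the law of the size under the normalized measure $W_l$. By \eqref{disk}, the functions $v\mapsto L^2\pi_l(\lfloor vL^2/\fc\rfloor)$ are asymptotically equicontinuous on $\mathbb R$, uniformly for $\delta L\leq l\leq L$. Since $W^{\bullet\bullet}_p$ has bounded mass, this proves the proposition for the disk.

\subsection{The gluing lemma}

We first compare neighbourhoods of boundary points in different surfaces. Let $o$ be a corner of the first boundary of a map $U$. Let $B(U,o,\delta)$ be the ball of radius $\delta$ around $o$, together with the locations along the boundary, relative to $o$, of the boundary corners that it contains. We call this ball \emph{$\sigma$-narrow} if all these corners belong to the first boundary and are within $\sigma L$ of $o$ along it.

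\begin{lemma}\label{local}
Let $S'$ be an unmarked type, and let $\bp'/L$, $n'/L^2$ and $q/L$ stay in compact subsets of $(0,\infty)$. For every $\alpha>0$, every small $\sigma>0$, and every $\delta>0$ small enough in terms of $\alpha$ and $\sigma$, there is $C_1$ with the following property. For large $L$, one can remove from $W^{S'}_{\bp',n'}$ a part of mass at most $\alpha$ so that, under what remains, all the balls $B(U,o,\delta)$ are $\sigma$-narrow, and the law of each of them is at most $C_1$ times the law of the corresponding ball in a Boltzmann disk of perimeter $q$.
\end{lemma}

\begin{proof}
Add two marks if $S'$ is a disk, and let $H'$ be the collar of $U$. Replace what lies inside its top by an independent pointed Boltzmann disk. By \eqref{contig} and Lemma \ref{level}, the law of the resulting disk is $\lhd$ the Boltzmann law. For small $\delta$ we have $c_Lt(H')>2\delta$ with high probability, and the balls are then unchanged. So we may assume that $U$ is a Boltzmann disk, with perimeter $p'=p'_1$.

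Take $\sigma L<\frac14\min(p',q)$. By (R1), with high probability, any two corners at distance at most $2\delta$ are within $\sigma L$ of each other along the boundary. On this event, explore $U$ from $o$ as follows. Always peel next to a vertex of the unexplored boundary that is closest to $o$ in the explored map. When a step disconnects the unexplored map, fill in the part that does not contain the corner opposite $o$. Stop when the whole unexplored boundary is at distance more than $\delta$ from $o$.

The history of this exploration determines the ball, and it involves only the corners within $\sigma L+1$ of $o$. We break ties using only this part of the explored map. The same history is then possible in a disk of perimeter $q$, and gives the same ball. If it changes the perimeter by $\Delta\geq-2\sigma L-O(1)$, the ratio of its probabilities in the two disks is
\[
\frac{Z_{p'+\Delta}(1)\,Z_q(1)}{Z_{p'}(1)\,Z_{q+\Delta}(1)}\leq C\Big(\frac{q+\Delta}{p'+\Delta}\Big)^{5/2}\leq C_1.\qedhere
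\]
\end{proof}

Now let $S$ be an unmarked type other than the disk, and assume Proposition \ref{prop} for all types of larger Euler characteristic. Under $W^S_{\bp,n}$, the map $T$ is glued from its collar $H$ and the map $U$ left after the first nontrivial step. The interface is the top of $H$, which is glued along one or two arcs of $\partial U$. We call the endpoints of these arcs, in $H$ and in $U$, the \emph{special corners}. Any two of them are joined by a chain with a bounded number of jumps and of edges. By \eqref{decomp}, Proposition \ref{collar} and the induction hypothesis, $H$ and the components of $U$ are tight.

\begin{lemma}\label{glue}
Let $\eta,\sigma>0$. Under $W^S_{\bp,n}$, the following holds with high probability, for suitable constants $K$ and $\delta'>0$.
\begin{itemize}
\item[\rm(a)] We have $d^{(K)}\leq d_T+\eta$ on $H\sqcup U$.
\item[\rm(b)] Let $y\in U$ be an interface corner more than $2\sigma L$ away from the special corners along the interface. Then every $y'\in U$ with $d_T(y,y')\leq\delta'$ satisfies $d_U(y,y')\leq\eta$.
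\end{itemize}
\end{lemma}

\begin{proof}
We restrict to $\ve$-good decompositions in which each component of $U$ has volume at least $\ve$. Let $\Sigma$ be the set of vertices of $H$ and $U$ within $2\sigma L$ of a special corner along the top or along $\partial U$. We may decrease $\sigma$. By tightness of the loops, we may then assume that any two points of $\Sigma$ are joined by a chain of length at most $\eta$ with a bounded number of jumps. We may also assume that $\operatorname{diam}T\leq A$.

Choose $\delta<\eta/2$ and $C_1$ as in Lemma \ref{local}, for each new boundary of $U$. Take $N$ equally spaced corners on the top, keep those that are more than $\sigma L$ away from the special corners, and call the corresponding corners of $U$ \emph{centres}. For large $N$, with high probability, every interface corner of $U$ outside $\Sigma$ is within distance $\delta/2$ in $U$ of a centre.

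Fix a centre $o$. Let $B=B(U,o,\delta)$, which is $\sigma$-narrow, and let $B'$ be the concentric ball of radius $\delta/2$. Let $Y$ be the graph obtained by gluing $B$ to $H$. Call \emph{exits} the top vertices of $H$ that are not glued to $B$, and the vertices of $B$ at the maximal allowed distance from $o$. A path of $T$ starting in $B'$ lifts to $Y$ until it reaches an exit. Consider the following properties, which depend only on $H$, $B$ and the location of the centre on the top.
\begin{itemize}
\item[(P1)] The distance in $Y$ from $B'$ to the exits is larger than $2\delta'$.
\item[(P2)] If $y\in B'$ and $d_Y(y,y')\leq\delta'$, there is a chain in $H\sqcup B$ from $y$ to $y'$ with at most $K'$ jumps and length at most $d_Y(y,y')+\eta'$.
\end{itemize}

We first check these properties when $H$ has law $\Gamma_{p_1}$ and $U$ is replaced by a Boltzmann disk $U^*$ filling the top, which gives a disk $X$. This law is $\lhd\ \Q_L$. Every exit is, or is glued to, a point of $U^*$ at distance at least $\delta/3$ from $B'$ in $U^*$. By the injectivity in Lemma \ref{det}(i), property (P1) holds with high probability for small $\delta'$. Now fix any $\eta'<\delta'$. Lemma \ref{generic}(a) provides $K'$ and a chain in $H\sqcup U^*$ of length at most $d_X(y,y')+\eta'\leq d_Y(y,y')+\eta'\leq2\delta'$. By (P1), this chain stays in $H\sqcup B$. So (P2) also holds with high probability.

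We transfer this to $T$. The Boltzmann disk is invariant under reflection, so the direction in which an arc of $\partial U$ is glued does not matter. By \eqref{decomp} and Lemma \ref{local}, apart from the mass removed in that lemma, the measure of the event that (P1) or (P2) fails at some centre is at most $CC_1N$ times the corresponding measure for $X$. The constants $C_1$ and $N$ were fixed before $\delta'$. Hence we can choose $\delta'\leq A$, then $\eta'=\min(\eta\delta'/A,\delta'/2)$, and then $K'$, so that (P1) and (P2) hold at all centres with high probability.

Property (P1) gives (b). For (a), take a geodesic of $T$. If it meets $\Sigma$, replace the part between its first and last visits to $\Sigma$ by a chain of length at most $\eta$. On each remaining part, proceed as follows. Follow the geodesic to its next visit to the interface, which occurs in one of the balls $B'$. Replace the next portion of length $\delta'$ by the chain given by (P2), and repeat. There are at most $A/\delta'+2$ such replacements in all. We obtain a chain with a bounded number of jumps, whose length exceeds that of the geodesic by at most $4\eta$. Since $\eta$ is arbitrary, this proves (a).
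\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Set $\mathcal W^{S'}_{\ba',v'}=0$ for $v'\leq0$. If $S'$ has two components, define $\mathcal W^{S'}_{\ba',v'}$ by integrating the product of the measures of the components over the splitting of the volume $v'$. Let $u$ be the position of the nontrivial step, divided by $L$. We use \eqref{decomp}, the bounds following it, Proposition \ref{collar} and the induction hypothesis. For each boundary reached, each orientation and each $S'$, they show that the law of $(H,u,U)$ under $W^S_{\bp,n}$ converges weakly to
\begin{equation}\label{limit}
\Gamma^\infty_{a_1}(\dd H)\,\dd u\,\mathcal W^{S'}_{\ba',\,v-V(H)}(\dd U).
\end{equation}
This limit is the same in both models. It is nonzero whenever $S'$ is connected, by the last assertion of Proposition \ref{collar}. At least one connected $S'$ occurs: use (A) if $k\geq2$, (B) if $S$ is non-orientable, and (C) otherwise.

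By the Skorokhod representation theorem, assume that $(H,u,U)$ converges almost surely. The loops converge uniformly, so the set of glued pairs converges in the Hausdorff sense. Hence, for each $K$, the function $d^{(K)}$ converges uniformly to its analogue for the limiting pieces. We have $d_T\leq d^{(K)}$, and Lemma \ref{glue}(a) gives the reverse inequality up to an arbitrarily small error. Therefore $d_T$ converges uniformly, in measure, to the quotient pseudo-metric $d=\inf_Kd^{(K)}$ on the limiting space $H\sqcup U$. The volume measure and the loops of $T$ are inherited from the pieces. So $T$ converges in $\M_k$ to the metric gluing of $H$ and $U$. We define $\mathcal W^S_{\ba,v}$ as the image of the sum of the measures \eqref{limit} under this gluing.

It remains to identify the topology. A point outside the interface is at positive $d$-distance from all other points. By Lemma \ref{glue}(b), with $\eta$ and $\sigma$ arbitrarily small, a non-special interface point of $U$ is at positive $d$-distance from all other points of $U$. The special points are all identified by the gluing. The natural map from the topological gluing to the metric gluing is thus a continuous bijection from a compact space, and hence a homeomorphism. By Proposition \ref{collar} and the induction hypothesis, the topological gluing attaches an annulus to $S'$ by reversing the nontrivial step, with the peeled triangle or edge contracted to a point. It is therefore homeomorphic to $S$, with the right boundary loops. \qed

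\section{Small boundaries}\label{sec:small}

We now allow some of the $a_i$ to vanish. The idea is to peel from each small boundary until its perimeter reaches $\ve L$.

For $p\leq\ell$, consider the collars with bottom perimeter $p$ that are stopped when the top perimeter first equals $\ell$. Their generating function is $\vartheta_{p,\ell}=G_{p,\ell}/G_{\ell,\ell}$, and $\vartheta_{p,\ell}(1)\asymp\sqrt{p/\ell}$ by \eqref{G}. Let $\Theta_{p,\ell}$ be the probability measure proportional to $w$ on these collars.

\begin{lemma}\label{hull}
Let $E$ have law $\Theta_{p,\ell}$. Then $|E|/\ell^2$ and the graph diameter of $E$ divided by $\sqrt\ell$ are tight, uniformly in $1\leq p\leq\ell/2$. If $p/\ell\to0$, then $\fc|E|/\ell^2$ has a limit law, which is the same in both models.
\end{lemma}

\begin{proof}
Glue an independent collar of law $\Theta_{1,p}$ below $E$, and an independent pointed Boltzmann disk $U$ on its top. This gives a pointed disk $X$ of perimeter $1$, from which the pieces can be recovered by peeling. The probability of a given outcome is $w(X)/(\vartheta_{1,p}(1)\vartheta_{p,\ell}(1)Z^\bullet_\ell(1))\leq C\ell\,w(X)$. The event $\{|U|\geq\ell^2\}$ is independent of $E$ and has probability at least $c$. On this event, the law of $X$ is therefore dominated by a mixture of uniform disks of sizes $n\geq\ell^2$ with weights $C\ell n^{-3/2}$.

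Disks of perimeter $1$ are rooted maps of the sphere, up to a local change at the root. Their graph diameter divided by $n^{1/4}$ is tight \cite{LG13}. Heights in $E$ exceed distances in $X$ to the bottom of $E$ by at most $2$. So $|E|/\ell^2$ and the maximal height in $E$ divided by $\sqrt\ell$ are tight.

We still have to bound the diameter in $E$ of the bottom, which is only an issue when $p\to\infty$. The initial part of $E$, up to the time when the perimeter reaches $2p$, has law $\Theta_{p,2p}$. Filling it with a pointed Boltzmann disk gives a law at most $C$ times that of a pointed Boltzmann disk of perimeter $p$. By Lemma \ref{det} with $j=1$ and $L=p$, its graph diameter divided by $\sqrt p$ is tight.

Finally, by \eqref{G} and \eqref{expan}, if $p/\ell\to0$ then $\E[e^{-s^2\fc|E|/(2\ell^2)}]$ converges to $e^{-s/2}\big/\int_0^1e^{-3sx^2/2}\dd x$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
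Let $I=\{i:a_i=0\}$ and $\ell=\lfloor\ve L\rfloor$. We add three marks to $S$. This does not change the law of the unmarked map, but it makes $S$ stable and the exponent $\gamma$ in \eqref{point} at least $1/2$. Set $\Lambda=n^\gamma\prod_i\sqrt{p_i}$.

Peel successively from each boundary $i\in I$ until its perimeter equals $\ell$. We call this a success if all steps are trivial. In that case we obtain collars $E_i$, $i\in I$, and a map $U$ of type $S$. The perimeters $\bp^\ve$ of $U$ are obtained from $\bp$ by replacing $p_i$ with $\ell$ for $i\in I$. By \eqref{point}, the total weight of the successful maps with given collars is
\begin{equation}\label{succ}
Z^S_{\bp^\ve}\Big[n-\sum_{i\in I}|E_i|\Big]\prod_{i\in I}w(E_i)\ \leq\ C\Lambda\prod_{i\in I}\Theta_{p_i,\ell}(E_i),
\end{equation}
where $C$ does not depend on $\ve$. Summing the left-hand side for one fixed small value of $\ve$, and using Proposition \ref{prop} and Lemma \ref{hull}, we get $Z^S_\bp[n]\geq c\Lambda$ for large $n$.

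If the exploration fails at boundary $i$, the first nontrivial step from that boundary occurs at a perimeter $q<\ell$. Suppose that the map left by the previous explorations has size $n'\leq n$. Apply Lemma \ref{bounds} to it, with $\sqrt{n'}$ in place of $L$. The weight of such maps is at most $C\ell\,(n')^{\gamma-1/2}$ times the product of the square roots of their perimeters. Since $\gamma\geq1/2$, summing over the previous collars shows that failure has weight at most $C\ve\Lambda$.

So success has probability at least $1-C\ve$, and on this event the law of the collars is at most $C\prod\Theta_{p_i,\ell}$. Let $\hat U$ be obtained from $U$ by contracting each boundary $i\in I$ to a point, with perimeter $0$. The distance in $\M_k$ between $T_n$ and $\hat U$ is at most $C\sum_{i\in I}(\operatorname{diam}E_i+V(E_i))+o(1)$. By Lemma \ref{hull}, it tends to $0$ in probability as $n\to\infty$ and then $\ve\to0$.

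Now fix a small $\ve$, and condition on success and on $\sum V(E_i)\leq v_0$. Here $v_0\in(\frac14,\frac12)$ is not an atom of the limit law of this sum under $\prod\Theta_{p_i,\ell}$. The conditioning event has probability close to $1$. By \eqref{succ}, $U$ is then a uniform map whose size is random, with explicit weights. Proposition \ref{prop} and the last assertion of Lemma \ref{hull} show that its law converges. The limit depends neither on the model nor on the sequence $\bp(n)$. The same holds for $\hat U$, because contraction is continuous on $\M_k$.

Letting $\ve\to0$, we see that the laws of $T_n$, for the two models and any two admissible sequences of perimeters taken together, form a Cauchy sequence for the Prokhorov metric. As $\M_k$ is complete and separable, this completes the proof.
\end{proof}

\noindent\textbf{Remark.} Opening the root edge turns a rooted map of a closed surface into a map with one boundary of perimeter $1$. So the convergence also holds for $k=0$.

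\section{The free annulus and the free M\"obius band}\label{sec:free}

For the annulus and the M\"obius band, the exponent $\gamma$ in \eqref{point} is $-3/2$ and $-5/4$ respectively. Hence $w$ can be normalized, which defines the Boltzmann law. Let $\mathbf S_{\ba,v}$ have law proportional to $\mathcal W^S_{\ba,v}$. It is obtained from $\mathbf S_{\ba/\sqrt v}$ by scaling.

\begin{corollary}
Let $S$ be the annulus or the M\"obius band, and let $\bp/L\to\ba\in(0,\infty)^k$. Boltzmann triangulations of $S$ with perimeters $\bp$ converge in distribution in $\M_k$ to a space which, given its volume $V=v$, is distributed as $\mathbf S_{\ba,v}$. For $s\geq0$,
\[
\E[e^{-s^2V/2}]=\begin{cases}e^{-(a_1+a_2)s}&\text{for the annulus},\\[2pt]\frac13e^{-a_1s}+\frac23e^{a_1s/2}\operatorname{erfc}\big(\sqrt{3a_1s/2}\big)&\text{for the M\"obius band}.\end{cases}
\]
In particular, conditionally on its volume, the space $\mathbb C_{(a_1,a_2)}$ of \cite{LM} is the Brownian annulus of \cite{BM2}.
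\end{corollary}

The law of the volume of the annulus is not new. It can be read from the formula of \cite{Kri}, see also \cite{ARS}.

\begin{proof}
The convergence follows from Proposition \ref{prop} by summing over sizes, with domination provided by \eqref{point}. The last sentence then follows from \cite[Theorem 7.1]{LM} and Theorem \ref{main}.

Take $z=e^{-\fc s^2/(2L^2)}$ and write $a=a_1$. By \eqref{disk}, $Z_q(z)\sim\kappa q^{-5/2}(1+sb)e^{-sb}$ when $q/L\to b$. We pass to the limit in \eqref{rec} using \eqref{G} and \eqref{expan}, with the domination found in the proof of Lemma \ref{bounds}. Up to a factor not depending on $s$, the Laplace transform equals
\[
\int_0^a\frac{\dd x}{\sqrt{a-x}}\,e^{-s(a-x)}\int_x^\infty\dd b\;e^{-s(b-x)/2}\,\Phi(b).
\]

For the annulus, $\Phi(b)=y^{-5/2}(1+sy)e^{-sy}$ with $y=b+a_2$. The function $y^{-5/2}(1+sy)e^{-3sy/2}$ has primitive $-\frac23y^{-3/2}e^{-3sy/2}$. So the double integral is $e^{-s(a+a_2)}$ times a quantity that does not depend on $s$.

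For the M\"obius band, $\Phi(b)=b^{-3/2}(1+sb)e^{-sb}$. With $\lambda=3s/2$, an integration by parts turns the double integral into
\[
e^{-sa}\int_0^a\frac{\dd x}{\sqrt{a-x}}\Big(\frac2{\sqrt x}-2s\int_0^\infty\frac{e^{-\lambda y}\,\dd y}{\sqrt{x+y}}\Big)=e^{-sa}\Big(2\pi-4s\int_0^\infty e^{-\lambda y}\arctan\sqrt{a/y}\;\dd y\Big).
\]
The last integral equals $\frac\pi{2\lambda}\big(1-e^{\lambda a}\operatorname{erfc}\sqrt{\lambda a}\big)$. Dividing by the value $2\pi$ at $s=0$ gives the formula.
\end{proof}

\end{document}
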